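\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{{\rm d}}
\allowdisplaybreaks

\title{Beta Integrals over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct hypergeometric functions over an arbitrary number field whose symmetry transformations are generated by the beta integrals over its completions. They are sums over the rational points of the projective line, their parameters are Hecke characters, and their groups of functional equations are the Weyl groups of $D_n$, $E_6$, $E_7$ and $E_8$. We prove that they are meromorphic everywhere and that their poles are labelled by roots. Each residue is a product of local Euler integrals and $h-2$ Hecke $L$-functions, where $h$ is the Coxeter number. Over $\Q$ this gives a complete asymptotic expansion, with an error smaller than any power, for ternary additive divisor sums with an explicit correction at square factors of the greatest common divisor.
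\end{abstract}

\section{Introduction}

Euler's beta integral has been generalized in two directions. One can deform the gamma function, and this road leads through the Askey--Wilson and Rahman integrals to the elliptic beta integral \cite{Sp}. One can also change the field of integration. Over the complex numbers one has \cite{GGV}
\begin{equation}\label{cbeta}
\int_\C [x-y]^{\alpha-1}[y]^{\beta-1}\frac{\dd^2y}{\pi}
=\frac{{\bf\Gamma}(\alpha|\alpha'){\bf\Gamma}(\beta|\beta')}{{\bf\Gamma}(\alpha+\beta|\alpha'+\beta')}[x]^{\alpha+\beta-1},
\qquad {\bf\Gamma}(\alpha|\alpha')=\frac{\Gamma(\alpha)}{\Gamma(1-\alpha')},
\end{equation}
where $[x]^\alpha=x^\alpha\bar x^{\alpha'}$ and $\alpha-\alpha'\in\Z$. Sarkissian and Spiridonov \cite{SS} joined the two roads at the top: the general hyperbolic beta integral, and the $W(E_7)$ transformations which it generates, degenerate to identities for ${\bf\Gamma}$. They also argued that the list of beta integrals remains open.

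The field $\C$ is only one of the possible completions of a number field $K$. Formula \eqref{cbeta} holds over every completion \cite{GGP}, and so does its star-triangle form (for $\Q_p$ see also \cite{GK}). It is therefore natural to ask for a theory over $K$ itself. Multiplying the local beta functions together does not give one, since the regularized product is elementary \cite{FW,Vl} by the functional equation of the zeta function. In this paper we keep the local integral operators and form a sum over rational points,
\begin{equation}\label{Zintro}
Z(s;g)=\sum_{x\in\mathbb P^1(K)\setminus\{\text{three points}\}}\ \prod_{v\in S}g_v(x)\prod_{v\notin S}H_v(x;s).
\end{equation}
Here $S$ is a finite set of places, the $g_v$ are test functions, and $s$ assigns a Hecke character to each node of a Dynkin diagram of type $D_n$, $E_6$, $E_7$ or $E_8$. The weights $H_v$ are explicit sums over chains of positive roots.

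Our main result, Theorem~\ref{main}, says that the local star-triangle relations generate the full Weyl group of functional equations for \eqref{Zintro}. The function is meromorphic on the whole parameter space, and its poles lie on the hyperplanes $\beta=1$, where $\beta$ is a root. The residues are the global counterpart of a beta integral evaluation: their arithmetic part is a product of $h-2$ Hecke $L$-functions.

The second result, Theorem~\ref{count}, is a consequence for $K=\Q$. Let $d_n(a)$ be the number of ordered factorizations of $a$ into $n$ factors. For $E_8$ the coefficients of \eqref{Zintro} become explicit positive integers $\mathfrak d(a,b,c)$, equal to $d_2(a)d_3(b)d_5(c)$ whenever $\gcd(a,b,c)$ is squarefree. For smooth $f$ with compact support in $(0,\infty)^2$ and every $M$ we obtain
\begin{equation}\label{E8}
\sum_{a+b=c}\mathfrak d(a,b,c)f\Big(\frac aX,\frac bX\Big)=\sum_{k=1}^6X^{1+1/k}P_k(\log X)+O\big(X^{-M}\big).
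\end{equation}
If $f\ge0$ and $f\ne0$, the polynomials $P_1,\dots,P_6$ have degrees exactly $7,8,7,6,3,4$. Only the first term is predicted by the circle method.

Averages of triple divisor correlations were studied by Browning \cite{Br} and Blomer \cite{Bl}. When two of the factors are $d_2$, which is our type $D$, the spectral theory of ${\rm GL}(2)$ is available. The leading term for $d_k(a)d_l(a+b)$ with a fixed shift was recently obtained by Walsh \cite{Wa}. We know of no published continuation to the whole space, or complete expansion such as \eqref{E8}, in type $E$.

Several ingredients come from earlier work. The operator form of the star-triangle relation and its reading as a Coxeter relation appear in \cite{Is,DM}. The action of Euler transforms on local exponents is Katz's middle convolution \cite{Ka}, whose root system was identified by Crawley-Boevey \cite{CB}. The strategy of correcting local factors and applying the tube theorem is that of multiple Dirichlet series \cite{DGH,CG}, where the coefficients are built from quadratic characters or Gauss sums. The use of Poisson summation in Section~\ref{II} is the standard one for Eisenstein series \cite{JS}.

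\section{Gamma function over a local field}

Let $F$ be a local field of characteristic zero, with normalized absolute value $|\cdot|$, a nontrivial additive character $\psi$ and the self-dual measure. As in \eqref{cbeta}, we write quasi-characters of $F^\times$ as $[x]^\alpha$ and use additive notation for $\alpha$. A complex number $\alpha$ stands for $|x|^\alpha$, and $\re\alpha$ is defined by requiring that $[x]^\alpha$ have modulus $|x|^{\re\alpha}$. The distribution $[x]^\alpha$ is meromorphic in $\alpha$. The gamma function of $F$ is defined by \cite{GGP,Ta}
\[
\int_F\psi(xy)[y]^{\alpha-1}\dd y=\Gamma_F(\alpha)[x]^{-\alpha},
\qquad\text{and}\qquad \Gamma_F(\alpha)\Gamma_F(1-\alpha)=[-1]^\alpha .
\]
For the standard characters $\psi$ one has $\Gamma_\C(\alpha)={\rm i}^{\alpha-\alpha'}(2\pi)^{1-\alpha-\alpha'}{\bf\Gamma}(\alpha|\alpha')$ and, for $\alpha\in\C$, $\Gamma_\R(\alpha)=2(2\pi)^{-\alpha}\Gamma(\alpha)\cos\frac{\pi\alpha}2$.

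Let $\re\alpha,\re\lambda>0$ and $\re(\alpha+\lambda)<1$. The beta integral over $F$ reads \cite{GGP}
\begin{equation}\label{beta}
\int_F[x-y]^{\alpha-1}[y]^{\lambda-1}\dd y=\frac{\Gamma_F(\alpha)\Gamma_F(\lambda)}{\Gamma_F(\alpha+\lambda)}[x]^{\alpha+\lambda-1}.
\end{equation}
The substitution $y\to1/y$ reduces to it the star-triangle relation
\begin{equation}\label{STR}
\int_F[x-y]^{\lambda-1}[y]^{-\alpha-\lambda}[y-z]^{\alpha-1}\dd y
=\frac{\Gamma_F(\alpha)\Gamma_F(\lambda)}{\Gamma_F(\alpha+\lambda)}[x]^{-\alpha}[x-z]^{\alpha+\lambda-1}[z]^{-\lambda}.
\end{equation}

Consider the plane $V=\{a=(a_1,a_2,a_3):a_1+a_2+a_3=0\}$ with the form $\langle a,b\rangle=a_1b_2-a_2b_1$, which is invariant under cyclic permutations. The line $\mathbb P(V)$ has three \emph{marked points} $a_e=0$, $e\in\Z/3\Z$. The $e$-th \emph{chart} is $(a_e,a_{e+1})=(x,1)$. A function $g$ has degree $-1-\alpha$ if $g(ua)=[u]^{-1-\alpha}g(a)$. Its Euler transform is the function of degree $-1+\alpha$ given in a chart by
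\begin{equation}\label{T}
(T_\alpha g)(x)=\frac1{\Gamma_F(\alpha)}\int_F[x-y]^{\alpha-1}g(y)\dd y .
\end{equation}
Put $\widehat\Phi(a)=\int_V\Phi(b)\psi(\langle b,a\rangle)\dd b$. The definition of $\Gamma_F$ gives
\begin{equation}\label{TF}
g(a)=\int_F\Phi(ua)[u]^{1+\alpha}\frac{\dd u}{|u|}
\quad\Longrightarrow\quad
(T_\alpha g)(a)=\int_F\widehat\Phi(ua)[u]^{1-\alpha}\frac{\dd u}{|u|},
\end{equation}
first for $0<\re\alpha<1$ and then by continuation. Hence $T_\alpha$ does not depend on the chart. Since $\Phi\mapsto\widehat\Phi$ is an involution, $T_{-\alpha}T_\alpha=1$.

Let $\|a\|$ be the standard norm of $(a_1,a_2)$, scaled so that $\|ua\|=|u|\|a\|$. We measure homogeneous functions by their $C^N$-norms on the sphere $\|a\|=1$. For non-archimedean $F$, the symbol $C^N$ denotes the H\"older class of exponent $N$. The kernel of $T_\alpha$ is a multiple of $[\langle a,b\rangle]^{\alpha-1}$. Thus $T_\alpha$ is a convolution on the maximal compact subgroup of ${\rm SL}(V)$, and it acts on distributions. For bounded $\re\alpha$ it loses a bounded number of derivatives. Its kernel is smooth off the diagonal of $\mathbb P(V)^2$, so $T_\alpha g$ is smooth wherever $g$ is. After the poles in $\alpha$ are cleared, the corresponding estimates are polynomial in $\alpha$, by Stirling's formula.

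\section{Weyl group from the star-triangle relation}\label{local}

Let $(n_1,n_2,n_3)$ be $(2,2,n-2)$ with $n\ge4$, or $(2,3,3)$, $(2,3,4)$, $(2,3,5)$. The corresponding Dynkin diagram $D_n$, $E_6$, $E_7$, $E_8$ has a central simple root $\alpha$ and three legs $\alpha_{e,1},\dots,\alpha_{e,n_e-1}$, numbered outwards. We write $n$ for the rank and $\sigma_0,\sigma_{e,i}$ for the simple reflections generating the Weyl group $W$. Roots have square length $2$. Put
\[
\lambda_{e,1}=0,\qquad \lambda_{e,i}=\alpha_{e,1}+\dots+\alpha_{e,i-1},\qquad 2\le i\le n_e .
\]
The \emph{level} of a root is its coefficient at $\alpha$. The highest level is $k_*=2,3,4,6$, respectively. Let $\Delta_k$ be the set of roots of level $k$; those in $\Delta_0$ are the differences $\lambda_{e,i}-\lambda_{e,j}$, $i\ne j$.

A root in $\Delta_k$ has the form $\beta=k\alpha+\sum m_{e,i}\lambda_{e,i}$ with $\sum_im_{e,i}=k$ for each $e$. The group $W_0=S_{n_1}\times S_{n_2}\times S_{n_3}$ generated by the $\sigma_{e,i}$ permutes the $m_{e,i}$. For $k\ge1$ we have $m_{e,i}-m_{e,j}=(\beta,\lambda_{e,i}-\lambda_{e,j})\in\{0,\pm1\}$, so $\Delta_k$ is a single $W_0$-orbit. In particular, $\Delta_1$ consists of the roots $\alpha+\lambda_{1,i}+\lambda_{2,j}+\lambda_{3,l}$.

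A \emph{parameter} is a homomorphism $s$ from the root lattice to the group of quasi-characters, and $(ws)(\beta)=s(w^{-1}\beta)$. We often denote a root and its value at $s$ by the same letter. We fix a unitary parameter $s^0$ and let $s=s^0+s'$, where $s'$ runs over $\C^n$.

An \emph{elementary factor of type $\beta$} is a function $s'(\beta)-c$ or $1-cq^{-s'(\beta)}$, with constants $c$ and $q>1$. A function of $s$ with values in a normed space is \emph{tame} on a tube $\re s\in B$, with $B$ bounded, if it becomes holomorphic and polynomially bounded there after multiplication by finitely many elementary factors. We call these factors its denominators.

Let $m$ run over the monomial characters: $x^j$ for $\R$ and $x^j\bar x^{j'}$ for $\C$, with $j,j'\ge0$, and only the trivial character for other fields. Fix a smooth cutoff $\eta$ with small support, equal to $1$ near $0$. Let $\varphi_{e,\mu}$ be the function of degree $-1-\alpha$ equal to $[x]^\mu\eta(x)$ in the $e$-th chart. A family $g(s)$ of degree $-1-\alpha$ is \emph{admissible} if, for every bounded $B$ and every $N$, it has a finite expansion
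\begin{equation}\label{adm}
g=\sum_{e,i,m}c_{e,i,m}(s)\,\varphi_{e,\lambda_{e,i}+m}+r(s)
\end{equation}
with tame coefficients, where $r$ is tame in $C^N$ and vanishes to order $N$ at the marked points. For generic $s$ the characters $\lambda_{e,i}+m$ at a given point are distinct. Therefore each coefficient is determined by $g$ once $N$ is large, and \eqref{adm} extends $g$ to a well-defined distribution. We write $c_{e,i}(g)$ for the coefficient with $m=0$.

A \emph{test family} is an entire family of smooth functions that vanish in a fixed neighbourhood of the marked points and are polynomially bounded in each $C^N$ on each such tube.

Define
\[
A_{\sigma_0}=T_\alpha,\qquad A_{\sigma_{e,1}}=[a_e]^{-\alpha_{e,1}},\qquad A_{\sigma_{e,i}}=1\quad(i\ge2).
\]

\begin{lemma}\label{loc}
Each $A_\sigma$ takes admissible families with parameter $s$ to admissible families with parameter $\sigma s$. The $A_{\sigma_{e,i}}$ create no new denominators, and $A_{\sigma_0}$ creates only denominators whose types have level $0$ or $1$. One has
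\begin{equation}\label{cT}
c_{e,i}(T_\alpha g)=\frac{\Gamma_F(1+\lambda_{e,i})}{\Gamma_F(1+\alpha+\lambda_{e,i})}c_{e,i}(g),\qquad i\ge2 .
\end{equation}
The composition $A_w$ of these operators along a word, each taken at the current parameter, depends only on $w\in W$.
\end{lemma}

\begin{proof}
Multiplication by $[a_e]^{-\lambda_{e,2}}$ replaces $\alpha$ by $\alpha+\lambda_{e,2}$ and the exponents $\lambda_{e,i}$ by $\lambda_{e,i}-\lambda_{e,2}$. This is the action of $\sigma_{e,1}$. The remainder loses boundedly many derivatives and orders of vanishing. At the other two marked points we expand the smooth multiplier by Taylor's formula.

Now apply $T_\alpha$. The remainder and the smooth terms with $i=1$ go to functions of large finite smoothness, which we expand again by Taylor's formula. Let $\mu=\lambda_{e,i}+m$ with $i\ge2$. The distribution $[a_e]^\mu[a_{e+1}]^{-1-\alpha-\mu}$ is tame, with denominators of types $\lambda_{e,i}$ and $\alpha+\lambda_{e,i}$. By \eqref{beta} and continuation, $T_\alpha$ takes it to
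\[
\frac{\Gamma_F(1+\mu)}{\Gamma_F(1+\alpha+\mu)}[a_e]^{\mu+\alpha}[a_{e+1}]^{-1-\mu}.
\]
The original distribution coincides with $\varphi_{e,\mu}$ near $a_e=0$, and $\varphi_{e,\mu}$ is smooth elsewhere. Hence $T_\alpha\varphi_{e,\mu}$ is the same multiple of $\varphi_{e,\mu+\alpha}$ plus a smooth tame function. Since $\sigma_0$ sends $\alpha$ to $-\alpha$ and $\lambda_{e,i}$ to $\lambda_{e,i}+\alpha$ for $i\ge2$, this proves all assertions but the last.

The Coxeter relations of $W_0$ hold because a permutation which brings the $i$-th exponent to the first place acts by $[a_e]^{-\lambda_{e,i}}$. The relation $\sigma_0^2=1$ was checked above, and commutation with $\sigma_{e,i}$ for $i\ge2$ is evident. With $\lambda=\alpha_{e,1}$, the remaining relation is
\[
T_\lambda[a_e]^{-\alpha-\lambda}T_\alpha=[a_e]^{-\alpha}T_{\alpha+\lambda}[a_e]^{-\lambda}.
\]
It suffices to check it on each function $\varphi$ in \eqref{adm} and on functions with a fixed $C^N$ restriction to the sphere. If all simple roots have small positive real parts, these functions are continuous, and the relation follows from \eqref{STR} and Fubini's theorem. For large $N$ both sides are meromorphic on any prescribed tube with bounded base, so the relation holds there as well.
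\end{proof}

\section{A $p$-adic beta integral for root systems}\label{padic}

In this section $F$ is non-archimedean, with uniformizer $\varpi$ and residue field of size $q$, and $\psi$ and $s$ are unramified. Put
\[
t=q^{-1},\qquad z^\mu=[\varpi]^\mu,\qquad \zeta(\mu)=(1-z^\mu)^{-1}.
\]
We treat $t$ as a variable fixed by $W$. Write $\beta\le\gamma$ if $\gamma-\beta$ is a nonnegative combination of simple roots. For a positive root $\beta$, let $U_\beta$ be the set of roots $\gamma\ge\beta$. For an upward closed set $U$ of positive roots define
\begin{equation}\label{chi}
\chi(U)=\sum_{l\ge0}t^l\sum_{\substack{\gamma_1\le\dots\le\gamma_l\\ \gamma_j\in U}}z^{\gamma_1+\dots+\gamma_l}
=1+\sum_{\gamma\in U}tz^\gamma\chi_\gamma,\qquad \chi_\gamma:=\chi(U_\gamma).
\end{equation}
This is a polynomial in the $\zeta(1+\gamma)$, $\gamma\in U$. It satisfies $(1-tz^\beta)\chi_\beta=\chi(U_\beta\setminus\beta)$.

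For a simple root $\rho$ with reflection $\sigma$, the Demazure operator $D_\rho f=(f-z^{-\rho}\sigma f)/(1-z^{-\rho})$ is a projection onto the $\sigma$-invariants. The next lemma is a case of the path formula for Demazure characters \cite{Li}. We give a direct proof.

\begin{lemma}\label{dem}
Let $\beta\ne\rho$ be a positive root. If $(\beta,\rho)\le0$, then $\sigma U_\beta=U_\beta$. If $(\beta,\rho)=1$, then $U_\beta\cup\sigma U_\beta=U_{\beta-\rho}$. For every upward closed $U$ with $\rho\notin U$ one has $D_\rho\chi(U)=\chi(U\cup\sigma U)$.
\end{lemma}

\begin{proof}
Let $(\beta,\rho)\le0$ and $\gamma\ge\beta$. If $(\gamma,\rho)\le0$, then $\sigma\gamma\ge\gamma$. If $(\gamma,\rho)=1$, then $\rho$ occurs in $\gamma-\beta$, and again $\sigma\gamma\ge\beta$. This is the first assertion, and it gives one inclusion in the second. For the other, suppose that $\gamma\ge\beta-\rho$ but $\gamma\not\ge\beta$. Then $\rho$ does not occur in $\gamma-(\beta-\rho)$, so $(\gamma,\rho)=-1$ and $\sigma\gamma=\gamma+\rho\ge\beta$.

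For the last assertion we use induction on the power of $t$. Put $Y_\gamma=tz^\gamma\chi_\gamma$. If $(\gamma,\rho)=0$, the induction hypothesis gives $D_\rho Y_\gamma=Y_\gamma$ to the next order. If $(\gamma,\rho)=1$, the identity
\begin{equation}\label{leib}
D_\rho(z^\gamma f)=z^\gamma f+z^{\gamma-\rho}D_\rho f
\end{equation}
gives $D_\rho Y_\gamma=Y_\gamma+Y_{\gamma-\rho}$, and then $D_\rho Y_{\gamma-\rho}=0$ because $D_\rho^2=D_\rho$. It remains to sum over $U$, noting that $\gamma-\rho\in U$ implies $\gamma\in U$.
\end{proof}

We now define the weight $H(a;s)$. It has degree $-1-\alpha$. If $\|a\|=1$, then at least two coordinates are units. When the remaining coordinate $a_e$ has valuation $m\ge0$, we set $H(a;s)=H_e(m)$, where
\begin{equation}\label{H}
H_e(0)=\chi_\alpha,\qquad
H_e(m)=\sum_{1\le i_1\le\dots\le i_m\le n_e}z^{\lambda_{e,i_1}+\dots+\lambda_{e,i_m}}\chi_{\alpha+\lambda_{e,i_m}}\quad(m\ge1).
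\end{equation}

Consider first its behaviour under $W_0$. Introduce variables $x_{e,i}$, permuted by $W_0$, with $z^\alpha=x_{1,1}x_{2,1}x_{3,1}$ and $z^{\lambda_{e,i}}=x_{e,i}/x_{e,1}$. Fix a leg, write $x_i=x_{e,i}$ and $D_i=D_{\alpha_{e,i}}$, and put
\[
G_0(j)=\chi_{\alpha+\lambda_{e,j}},\qquad G_m(j)=\sum_{i\ge j}x_iG_{m-1}(i).
\]
Then $G_m(j)=D_jG_m(j+1)$, and $G_m(j)$ is invariant under all simple reflections in $W_0$ other than $\sigma_{e,j-1}$. For $m=0$ this is Lemma~\ref{dem}. The induction step follows from $D_j(x_{j+1}f)=x_{j+1}f+x_jD_jf$.

Thus $G_m(j)=D_j\cdots D_{n_e-1}\big(x_{n_e}^m\chi_{\alpha+\lambda_{e,n_e}}\big)$. Let $R_{e,i}$ be the image of $\chi_{\alpha+\lambda_{e,n_e}}$ under the transposition of the indices $i$ and $n_e$. Lagrange's formula for iterated divided differences, applied to $G_m(1)=x_1^mH_e(m)$ and to $G_0(2)$, yields
\begin{align}
H_e(m)&=\sum_{i\ge1}z^{m\lambda_{e,i}}R_{e,i}\prod_{j\ne i}\zeta(\lambda_{e,j}-\lambda_{e,i}),\label{Hexp}\\
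\chi_{\alpha+\alpha_{e,1}}&=\sum_{i\ge2}R_{e,i}\prod_{j\ne1,i}\zeta(\lambda_{e,j}-\lambda_{e,i}).\label{G2}
\end{align}
Since $G_m(1)$ is $W_0$-invariant, we obtain
\begin{equation}\label{HW0}
H(a;ws)=A_wH(a;s),\qquad w\in W_0 .
\end{equation}

We turn to the central reflection. Put
\[
C_0=(1-tz^\alpha)\chi_\alpha-\sum_e\chi_{\alpha+\alpha_{e,1}},\qquad
C_{e,i}=\big(1-tz^{\alpha+\lambda_{e,i}}\big)R_{e,i}\prod_{j\ne1,i}\zeta(\lambda_{e,j}-\lambda_{e,i})\quad(i\ge2).
\]
\emph{All these functions are invariant under $\sigma_0$.} Indeed, $U_\alpha\setminus\alpha$ is the union of the three sets $U_{\alpha+\alpha_{e,1}}$. By \eqref{chi} and inclusion-exclusion,
\[
C_0=\chi_{\alpha+\alpha_{1,1}+\alpha_{2,1}+\alpha_{3,1}}-\sum_{e<e'}\chi_{\alpha+\alpha_{e,1}+\alpha_{e',1}} .
\]
These four roots have scalar product $-1$ or $0$ with $\alpha$, so Lemma~\ref{dem} applies. Next, for $\lambda=\lambda_{e,n_e}$ the set $U_{\alpha+\lambda}\setminus\{\alpha+\lambda\}=U_\lambda\setminus\{\lambda,\sigma_0\lambda\}$ is $\sigma_0$-stable. This proves the claim for $C_{e,n_e}$. The other $C_{e,i}$ are obtained by permuting indices $\ge2$, which commutes with $\sigma_0$.

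Let $\Lambda=\{\|a\|\le1\}$ and $\Lambda_{e,l}=\{a\in\Lambda:|a_e|\le q^{-l}\}$. For $\re\lambda_{e,i}>0$, $i\ge2$, define
\begin{equation}\label{Phi}
\Phi=C_0{\bf 1}_\Lambda+\sum_e\sum_{i\ge2}C_{e,i}\sum_{l\ge0}z^{l\lambda_{e,i}}{\bf 1}_{\Lambda_{e,l}} .
\end{equation}
We claim that, wherever the respective series converge absolutely,
\begin{equation}\label{lift}
\sum_{k\in\Z}z^{k(1+\alpha)}\Phi(\varpi^ka)=H(a;s),\qquad
\sum_{k\in\Z}z^{k(1-\alpha)}\widehat\Phi(\varpi^ka)=H(a;\sigma_0s).
\end{equation}
The basic sum is
\[
\sum_{k\ge0}z^{k(1+\alpha)}\sum_{l=0}^{k+m}z^{l\lambda}
=\zeta(1+\alpha+\lambda)\big(\zeta(1+\alpha)+\zeta(-\lambda)(z^{m\lambda}-1)\big).
\]
By this and \eqref{G2}, the first series in \eqref{lift} equals
\[
\chi_\alpha+\sum_{i\ge2}\big(z^{m\lambda_{e,i}}-1\big)R_{e,i}\prod_{j\ne i}\zeta(\lambda_{e,j}-\lambda_{e,i})
\]
for $a$ as in \eqref{H}. This is $H_e(m)$ by \eqref{Hexp}. The Fourier transform of ${\bf 1}_{\Lambda_{e,l}}$ is $q^{-l}{\bf 1}_{\varpi^{-l}\Lambda_{e,l}}$. Hence the second series is obtained from the first by replacing $\alpha,\lambda_{e,i}$ with $-\alpha,\lambda_{e,i}+\alpha$ outside the coefficients $C$. The invariance of these coefficients proves \eqref{lift}.

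Finally we integrate $\Phi$. The same invariance and \eqref{G2} give
\[
\widehat\Phi(0)=C_0+\sum_{e,\,i\ge2}C_{e,i}\zeta(1+\lambda_{e,i})=\sigma_0\big((1-tz^\alpha)\chi_\alpha\big).
\]
For every positive root $\beta$ one has
\[
(1-tz^\beta)\chi_\beta\big|_{t=z^{-\beta}}=\prod_{\gamma>0,\ (\gamma,\beta)=-1}\zeta(\gamma).
\]
For the highest root both sides are $1$. To descend from $\beta$ to $\sigma\beta=\beta-\rho$, use $\chi_{\sigma\beta}=\zeta(-\rho)\chi_\beta+\zeta(\rho)\sigma\chi_\beta$. Only the second term is singular at $t=z^{-\sigma\beta}$. The product is therefore reflected by $\sigma$ and acquires the factor $\zeta(\rho)$, as required. Taking $\beta=\alpha$ and applying $\sigma_0$, we arrive at the evaluation
\begin{equation}\label{pbeta}
\int_V\Phi(a)\,\dd a=\prod_{\gamma\in\Xi}\zeta(1+\gamma)\quad\text{for }\alpha=1,
\qquad \Xi:=\{\gamma>0:(\gamma,\alpha)=-1\}.
\end{equation}
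Here $\alpha=1$ serves as the balancing condition. The $2h-4$ roots with $(\gamma,\alpha)=-1$ form pairs $\{\gamma,-\alpha-\gamma\}$. Since $\alpha$ is simple, each pair has exactly one positive member, and so $|\Xi|=h-2$.

\section{Transformation rule I}\label{I}

Let $K$ be a number field, $\A$ its ring of ad\`eles, and $\psi=\prod\psi_v$ a nontrivial character of $\A/K$. From now on $s=s^0+s'$ takes values in the quasi-characters of $\A^\times/K^\times$. Let $S$ be a finite set containing the archimedean places and those where $\psi$ or $s^0$ is ramified. We attach an index $v$ to the local objects defined above.

The partial Hecke $L$-function $\zeta^S(\mu)=\prod_{v\notin S}\zeta_v(\mu)$ is meromorphic, with polynomial growth in vertical strips. Its only pole is at $\mu=1$, with residue $\kappa>0$, and \cite{Ta}
\begin{equation}\label{tate}
\zeta^S(1-\mu)=\zeta^S(\mu)\prod_{v\in S}\Gamma_{K_v}(\mu).
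\end{equation}
For admissible families $g=(g_v)_{v\in S}$ define
\begin{gather}
Z(s;g)=\sum_{\substack{a\in V(K)/K^\times\\ a_1a_2a_3\ne0}}\ \prod_{v\in S}g_v(a)\prod_{v\notin S}H_v(a;s)+\sum_{e,i}Z_{e,i}(s;g),\label{Z}\\
Z_{e,i}(s;g)=\prod_{v\in S}c_{e,i}(g_v)\prod_{j\ne i}\zeta^S(\lambda_{e,j}-\lambda_{e,i})\prod_{v\notin S}R_{e,i,v}.\nonumber
\end{gather}
The summands are well defined because the characters are trivial on $K^\times$. In view of \eqref{Hexp}, the $Z_{e,i}$ are regularized contributions of the marked points. They vanish for test families, and then \eqref{Z} is \eqref{Zintro}.

Let $\Omega$ be the convex $W_0$-invariant set of real parameters at which all roots of positive level exceed $2$. Let $\re s$ lie in a bounded part of $\Omega$. Then $R_{e,i,v}=1+O(q_v^{-3})$, so the $Z_{e,i}$ are tame.

Replace $s$ by $ws$ and $g$ by $A_wg=(A_wg_v)$, where $w\in W_0$. By \eqref{HW0}, each term of the first sum is multiplied by values of Hecke characters at the $a_e\in K^\times$, which are $1$. The $Z_{e,i}$ are permuted, since the possible signs $\prod_{v\in S}[-1]_v^{\lambda}$ are also $1$.

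To estimate the first sum at a given $s$, we may therefore assume that all $\re\lambda_{e,i}\ge0$. Then the $g_v$ have tame bounds on the spheres. By \eqref{H}, $|H_{e,v}(m)|\le(m+1)^{n_e}(1+O(q_v^{-3}))$. Let $\mathcal N(a)=\prod_v\|a\|_v$ be the height. The product formula shows that the valuations $m_v$ belonging to $a$ satisfy $\prod q_v^{m_v}\ll\mathcal N(a)^3$. By the divisor bound, the summand is $O(\mathcal N(a)^{-3+\varepsilon})$, with a constant polynomial in $s$ once denominators are cleared. There are $O(T^2)$ points of height at most $T$ \cite{Sc}.

Thus \eqref{Z} converges and is tame over bounded parts of $\Omega$, and it is holomorphic there for test families. It satisfies
\begin{equation}\label{ruleI}
Z(s;g)=Z(ws;A_wg),\qquad w\in W_0,\quad \re s\in\Omega .
\end{equation}

\section{Transformation rule II}\label{II}

The reflection $\sigma_0$ moves $\Omega$ to a disjoint region, so we must first connect the two. Fix $R>2$, let $R'$ be sufficiently large in terms of $R$, and put
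\[
\Omega'=\{|\alpha|<R+1,\ \ \alpha_{e,i}>R'\ \text{for all }e,i\}.
\]
Let $\re s$ lie in a bounded part of $\Omega'$. We construct a function $\Phi=\prod_v\Phi_v$ on $V(\A)$.

For $v\in S$ put $\Phi_v(a)=g_v(a)\omega_v(\|a\|)$, where $\omega_v$ is smooth, compactly supported in $(0,\infty)$, and $\int\omega_v(|u|)\dd u/|u|=1$. Then $g_v$ and $\Phi_v$ are related as in \eqref{TF}. By \eqref{adm}, $\Phi_v$ is tame in $C^N$, where $N\to\infty$ as $R'\to\infty$. So $\widehat\Phi_v$ decays like a prescribed power, and \eqref{TF} is valid for $-R-1<\re\alpha<1$.

For $v\notin S$ take \eqref{Phi}. The chains occurring in the coefficients $C$ consist of positive roots other than $\alpha$, and these have large real parts. Also $|\zeta_v(\lambda_{e,j}-\lambda_{e,i})|\le2$ and $\sum_{i\ge2}\prod_{j\ne1,i}\zeta_v(\lambda_{e,j}-\lambda_{e,i})=1$. Consequently
\[
\Phi_v=\big(1+O(q_v^{-2})\big){\bf 1}_\Lambda+\sum_e\sum_{l\ge1}O\big(q_v^{-lR'}\big){\bf 1}_{\Lambda_{e,l}} .
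\]
It follows that $\Phi$ is continuous and compactly supported, and $\Phi(0)=0$.

Normalize $\dd^\times u$ to be $\dd u/|u|$ at the places in $S$ and to give the units volume $1$ elsewhere. For $M=R+4$ we have
\[
\int_{K_v^\times}\big|\widehat\Phi_v(ua)\big|\,|u|^M\dd^\times u\le B_v\|a\|_v^{-M},
\]
and the same for $\Phi_v$. Here $B_v=1+O(q_v^{-2})$ for $v\notin S$, and for $v\in S$ the bound is polynomial in $s$ once denominators are cleared. Put $\theta(u)=\sum_{a\ne0}\Phi(ua)$ and $\widehat\theta(u)=\sum_{a\ne0}\widehat\Phi(ua)$, with $a\in V(K)$. Since $\sum\mathcal N(a)^{-M}$ converges on $\mathbb P^1(K)$, both series are absolutely integrable against $|u|^M$ over $\A^\times/K^\times$. In particular, Poisson summation holds for almost every $u$:
\[
\theta(u)=|u|^{-2}\big(\widehat\theta(1/u)+\widehat\Phi(0)\big).
\]
The same estimates show that the function
\begin{equation}\label{E}
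E(s)=\int_{|u|\ge1}\big(\theta(u)[u]^{1+\alpha}+\widehat\theta(u)[u]^{1-\alpha}\big)\dd^\times u+\frac{\kappa\,\widehat\Phi(0)}{\alpha-1}
\end{equation}
is tame over bounded parts of $\Omega'$. The integral is taken in $\A^\times/K^\times$. The last term is omitted unless $\alpha$ is a power of the norm; with our measure $\kappa$ is the volume of the norm one id\`ele classes \cite{Ta}.

For $\re\alpha>2$, Poisson summation on $|u|\le1$ gives $E=\int\theta(u)[u]^{1+\alpha}\dd^\times u$. We unfold this integral and use \eqref{lift}. The result is the sum of $\prod g_v\prod H_v$ over all points of $\mathbb P^1(K)$, and the marked points contribute $\sum_eZ_{e,1}$. For $\re\alpha<-2$ we get in the same way $E=\int\widehat\theta(u)[u]^{1-\alpha}\dd^\times u$, which we unfold by \eqref{TF} and \eqref{lift}. Hence
\[
E(s)=\begin{cases}
Z(s;g)-\sum_{e,\,i\ge2}Z_{e,i}(s;g),&\re\alpha>2,\\[2pt]
Z(\sigma_0s;A_{\sigma_0}g)-\sum_{e,\,i\ge2}Z_{e,i}(\sigma_0s;A_{\sigma_0}g),&\re\alpha<-2 .
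\end{cases}
\]

It remains to compare the terms with $i\ge2$. With $\lambda=\lambda_{e,i}$ we can write
\[
Z_{e,i}(s;g)=\zeta^S(-\lambda)\zeta^S(1+\alpha+\lambda)\prod_{v\in S}c_{e,i}(g_v)
\bigg(\prod_{j\ne1,i}\zeta^S(\lambda_{e,j}-\lambda)\prod_{v\notin S}\frac{R_{e,i,v}}{\zeta_v(1+\alpha+\lambda)}\bigg).
\]
The Euler product converges over $\Omega'$, and the expression in large brackets is $\sigma_0$-invariant by Section~\ref{padic}. By \eqref{cT} and \eqref{tate}, the passage to $A_{\sigma_0}g$ multiplies $\prod c_{e,i}(g_v)$ by
\[
\frac{\zeta^S(-\lambda)\,\zeta^S(1+\alpha+\lambda)}{\zeta^S(-\lambda-\alpha)\,\zeta^S(1+\lambda)} .
\]
This compensates exactly for the change in the first two factors. Thus $E+\sum_{i\ge2}Z_{e,i}$ is a tame continuation of $Z(s;g)$ over $\Omega'$, and on the part with $\re\alpha<-2$ it satisfies
\begin{equation}\label{ruleII}
Z(s;g)=Z(\sigma_0s;A_{\sigma_0}g).
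\end{equation}

\section{General transformation rule and the global beta integral}

Call a word in the simple reflections \emph{good} for a root $\beta$ of positive level if it takes $\beta$ to $\alpha$ and applies $\sigma_0$ only when the current root has level at least $2$. Good words exist: lower the height by simple reflections until the level is $1$, and then use $W_0$.

\begin{theorem}\label{main}
For every number field $K$, every $s^0$ and all admissible $g$, the function $Z(s;g)$ continues meromorphically to all $s'\in\C^n$, and
\begin{equation}\label{FE}
Z(s;g)=Z(ws;A_wg),\qquad w\in W .
\end{equation}
Suppose that the $g_v$ are test families. Then $Z(s;g)\prod_\beta(\beta-1)$ is entire and polynomially bounded on tubes with bounded base. The product is over the roots of positive level for which $s(\beta)$ is a power of the norm. On the hyperplane $\beta=1$,
\begin{equation}\label{res}
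(\beta-1)Z(s;g)=\kappa\prod_{\gamma\in\Xi}\zeta^S\big(1+w^{-1}\gamma\big)\prod_{v\in S}\int_{K_v}(A_wg_v)(x)\,\dd x,
\end{equation}
where $w$ is a good word for $\beta$ and the integrals are understood by continuation.
\end{theorem}

\begin{proof}
Let $\xi$ be the real parameter with $\alpha=R$ and all $\alpha_{e,i}=R'+1$. The edges of the convex hull of $W\xi$ are the segments $w^{-1}[\xi,\sigma\xi]$, where $\sigma$ is a simple reflection. The segment $[\xi,\sigma\xi]$ lies in $\Omega$ if $\sigma\in W_0$, and in $\Omega'$ if $\sigma=\sigma_0$.

Over a thin neighbourhood of $w^{-1}[\xi,\sigma\xi]$ consider the tame function $Z(ws;A_wg)$. By \eqref{ruleI}, \eqref{ruleII} and Lemma~\ref{loc}, near the second endpoint it equals $Z(\sigma ws;A_{\sigma w}g)$. Distinct edges meet only at vertices. So these functions glue to one tame function over a connected neighbourhood of the union of the edges.

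Multiply it by a common denominator $P$. By Bochner's theorem \cite[Theorem 2.5.10]{Ho}, a holomorphic function on a tube with connected base extends to the tube over the convex hull. The extension takes no new values, as one sees by applying the theorem to $1/(f-c)$, so bounds are preserved. Polynomial bounds are preserved too: divide by a power of $C-\sum_js_j'^2$, with $C$ large. The convex hulls exhaust $\R^n$ as $R\to\infty$. This proves the continuation and \eqref{FE}. It also shows that every pole lies on a hyperplane where some root is constant.

Now let the $g_v$ be test families. A hyperplane on which a root of level zero is constant meets the tube over $\Omega$, where $Z$ is holomorphic. So it is not a pole. Let $\beta$ have positive level, and let $w$ be a good word for it. By Lemma~\ref{loc}, no step of this word creates a denominator whose type is the current image of $\beta$. Hence $A_wg$ has no denominator of type $\alpha$.

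By \eqref{FE}, it suffices to examine $Z(\,\cdot\,;A_wg)$ at a generic point of a hyperplane $\alpha={\rm const}$. For large $R$ we can choose this point over $\Omega'$. The terms $Z_{e,i}$ with $i\ge2$ and the integral in \eqref{E} are regular there. The only possible pole comes from $\kappa\widehat\Phi(0)/(\alpha-1)$. At $\alpha=1$ the factors $\widehat\Phi_v(0)$ with $v\in S$ are the integrals in \eqref{res}, and the others are given by \eqref{pbeta}. This proves \eqref{res}.

Thus $Z_1=Z\prod(\beta-1)$ is entire, and $PZ_1$ is polynomially bounded on the tube under consideration. Fix a small real vector $\nu$ on which no root vanishes. The mean of $\log|P|$ over the circle $s+{\rm e}^{{\rm i}\phi}\nu$ is bounded below uniformly in $s$. For linear factors this follows from Jensen's formula, and for exponential factors from periodicity and compactness. Subharmonicity of $\log|Z_1|$ now gives the stated bound.
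\end{proof}

The exponent in this bound depends only on the tube and on the exponents in the bounds for the $g_v$, because every estimate above is linear in each $g_v$. If no root of positive level has a power of the norm as its value, then $Z$ is entire. At a complex place, the last factor in \eqref{res} is the pairing of $g_v$ with an iterated Euler integral over $\C$, that is, with a hypergeometric function over the complex field.

\section{Limiting case I: additive divisor sums}

Let $K=\Q$, $S=\{\infty\}$ and $s^0=0$, with the standard $\psi$. Then $\kappa=1$, and from now on $\zeta$ denotes the Riemann zeta function. Set all $\alpha_{e,i}=0$. For positive integers $a+b=c$ we take $(a_1,a_2,a_3)=(a,b,-c)$.

Suppose that $p^k$ exactly divides $\gcd(a,b,c)$, and that the largest $p$-adic valuation among the coordinates is $k+m$, attained at $a_e$. Define
\begin{equation}\label{d}
\mathfrak d(a,b,c)=\prod_p\mathfrak d_p,\qquad
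\mathfrak d_p=\sum_{1\le i_1\le\dots\le i_m\le n_e}\ \sum_{l\ge0}\ \sum_{\alpha+\lambda_{e,i_m}\le\gamma_1\le\dots\le\gamma_l}p^{k-l}.
\end{equation}
The last sum runs over chains of roots whose levels add up to $k$, and we put $i_m=1$ when $m=0$. These are the coefficients of \eqref{H} in powers of $p^{-1-\alpha}$.

The poset $\Delta_1$ is a product of three chains. Hence the terms with $l=k$ give the $p$-part of $d_{n_1}(a)d_{n_2}(b)d_{n_3}(c)$, and for $k\le1$ there are no other terms. Therefore
\[
\mathfrak d(a,b,c)=d_{n_1}(a)d_{n_2}(b)d_{n_3}(c)\qquad\text{if }\gcd(a,b,c)\text{ is squarefree}.
\]

\begin{theorem}\label{count}
Let $f$ be smooth and compactly supported in $(0,\infty)^2$. There are polynomials $P_k$ such that, for every $M$ and $X\to\infty$,
\begin{equation}\label{asym}
\sum_{a+b=c}\mathfrak d(a,b,c)f\Big(\frac aX,\frac bX\Big)=\sum_{k=1}^{k_*}X^{1+1/k}P_k(\log X)+O\big(X^{-M}\big).
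\end{equation}
If $f\ge0$ and $f\ne0$, then $P_k$ is nonzero, of degree exactly $\sum_er_e(n_e-r_e)$, where $r_e$ is the remainder of $k$ modulo $n_e$.
\end{theorem}

\begin{proof}
Take the test family $g(a)=\int_\R f(ua)|u|^{1+\alpha}\dd u/|u|$. By Mellin inversion, the left-hand side of \eqref{asym} is
\[
\frac1{2\pi{\rm i}}\int_{\re\alpha=3}Z(s;g)X^{1+\alpha}\dd\alpha .
\]
For every $j$, the family $\alpha^jg$ is bounded in all $C^N$ on vertical strips. So $Z$ decays faster than any power there. On our line a root of level $k$ has the value $k\alpha$, and the only poles are at $\alpha=1/k$. Shifting the contour gives \eqref{asym}.

To find the degrees, let $s_k$ be the parameter with $\alpha=1/k$ and all $\alpha_{e,i}=0$. Let $\tau\in W$ be the operation which applies $\sigma_0$ and then, on each leg, moves the first exponent to the last place by $\sigma_{e,1},\dots,\sigma_{e,n_e-1}$. We claim that for $1\le j\le k$ the parameter $\tau^{j-1}s_k$ has
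\begin{equation}\label{orbit}
k\alpha=j,\qquad k\alpha_{e,i}=-\Big\lfloor\frac{j+i-1}{n_e}\Big\rfloor .
\end{equation}
This holds for $j=1$. Assume it for some $j<k$. By Hermite's identity $\sum_{l=j}^{j+n_e-1}\lfloor l/n_e\rfloor=j$, after $\sigma_0$ we have
\begin{equation}\label{orbit2}
k\lambda_{e,i}=\sum_{l=j+i-1}^{j+n_e-1}\lfloor l/n_e\rfloor\in[1,j],\qquad i\ge2 .
\end{equation}
The cyclic shifts then give the leg values in \eqref{orbit} for $j+1$, and $k\alpha=2j-\sum_e\lfloor j/n_e\rfloor$. For each of our triples one checks that $\sum_e\lfloor j/n_e\rfloor=j-1$ when $1\le j<k_*$. This proves the claim.

Put $w=\tau^{k-1}$ and $\beta=w^{-1}\alpha$. Then $s_k(\beta)=1$, so $\beta\in\Delta_k$. The word $w$ contains $\sigma_0$ exactly $k-1$ times, and $\sigma_0$ lowers a level $\ge2$ by at most one. Hence $w$ is good. We examine the two parts of \eqref{res} near $s_k$.

The $j$-th Euler transform in $A_w$ is $T_{j/k}$, whose kernel is positive. It is followed by multiplication by $\prod_e|a_e|^{-\mu_e}$, where $0<\mu_e\le j/k$ by \eqref{orbit2}. The next transform has the larger order $(j+1)/k$, so it converges and gives a bounded positive function on the sphere. The final integral converges because $\mu_e<1$. These inequalities persist near $s_k$. Thus $\int A_wg\,\dd x$ is holomorphic near $s_k$ and positive at $s_k$.

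All positive roots are nonnegative at $s_k$. A simple reflection permutes their values, except that it changes the sign of the value of its own root. By \eqref{orbit} and \eqref{orbit2}, each value whose sign is changed along $w$ lies in $(0,1)$. Hence all positive roots have values greater than $-1$ at $ws_k$. The zeta factors in \eqref{res} therefore have positive real arguments and do not vanish.

They have poles exactly when $w^{-1}\gamma\in\Delta_0$. Every $\delta\in\Delta_0$ with $(\delta,\beta)=-1$ occurs in this way. Indeed, the root $-\alpha-w\delta$ has the value $-1$ at $ws_k$, so it is negative, and then $w\delta\in\Xi$. By the description of $\Delta_k$ in Section~\ref{local}, the number of these $\delta$ is $d=\sum_er_e(n_e-r_e)$.

The other roots of $\Delta_k$ are reached by first applying an element of $W_0$, which fixes $s_k$ and acts trivially on $g$ there. Give the leg roots the values $\varepsilon\mu$, where $\mu$ is a generic parameter with $\mu(\alpha)=0$. The sum of the residues of $ZX^{1+\alpha}$ near $\alpha=1/k$ becomes
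\[
X^{1+1/k}\sum_{\beta\in\Delta_k}\frac{u_\beta(\varepsilon)X^{-\varepsilon\mu(\beta)/k}}{\varepsilon^d\prod_{\delta\in\Delta_0,\,(\delta,\beta)=-1}\mu(\delta)} .
\]
Here the $u_\beta$ are holomorphic at $0$, and $u_\beta(0)=u\ne0$ does not depend on $\beta$. This sum is a contour integral over a fixed small circle, so we may let $\varepsilon\to0$. We find that $\deg P_k\le d$ and that the coefficient of $(\log X)^d$ is
\[
\frac{u}{k^d\,d!}\sum_{\beta\in\Delta_k}\frac{\mu(\beta)^d}{\prod_{\delta\in\Delta_0,\,(\delta,\beta)=1}\mu(\delta)} .
\]
The last sum is the fixed point formula \cite{AB} for the degree of the product of Grassmannians $\prod_e{\rm Gr}(r_e,n_e)$ in its Pl\"ucker--Segre embedding. It is therefore positive.
\end{proof}

The degrees are $5,4,1$ for $E_6$ and $6,6,4,2$ for $E_7$. For $E_8$ we obtain \eqref{E8}.

\section{Limiting case II: the ordinary divisor function}

For $D_4$ the correction in \eqref{d} can be removed exactly. The only root of level $2$ is the highest root, and it can be appended to every chain. So on the line $\alpha_{e,i}=0$ the function $Z$ is $\zeta(1+2\alpha)$ times the corresponding series for $d_2(a)d_2(b)d_2(c)$.

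At $\tau s_2$ all four roots in $\Xi$ have the value $-\frac12$, and $\Gamma_\R(\frac12)=1$. We divide by $\zeta(1+2\alpha)$, move the contour to $\re\alpha=0$, and use \eqref{res}. This gives
\begin{multline*}
\sum_{a,b\ge1}d_2(a)d_2(b)d_2(a+b)f\Big(\frac aX,\frac bX\Big)=X^2Q(\log X)\\
+\frac{\zeta(1/2)^4}{2\zeta(2)}X^{3/2}\iint f(a,b)\int_\R\frac{\dd x}{\sqrt{|x(1+x)(bx-a)|}}\,\dd a\,\dd b+O(X),
\end{multline*}
with $\deg Q\le3$. Under the Riemann hypothesis the contour can be moved to $\re\alpha=-\frac14+\varepsilon$, and the error becomes $O(X^{3/4+\varepsilon})$. The density of the second term is a complete elliptic integral. The sum counts points on a quadric in six variables, and terms of this order for quadrics, with smooth weights in all variables, were found by Getz \cite{Ge}.

\section{Conclusion}

The beta integrals over the completions of a number field combine into exact functional equations for one sum over rational points. The star-triangle relation supplies the braid relations, Poisson summation supplies the central reflection, and the evaluation \eqref{pbeta} supplies the residues. The functions of \cite{SS} and ours acquire their Weyl groups by the same mechanism. We do not claim that the $W(E_7)$ function of \cite{SS} is a local factor of our $E_7$ series, and it would be interesting to relate the two through the Mellin--Barnes form of the operators $A_w$.

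Three questions are left open here. First, Theorem~\ref{count} concerns the corrected coefficients \eqref{d}. We have removed the correction only for $D_4$, and a complete expansion of the uncorrected sums in type $E$ would require strong uniformity in the set $S$.

Second, Lemma~\ref{loc} does not use the finiteness of $W$, but Lemma~\ref{dem} and the exhaustion by convex hulls do. The affine triples $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$ are the natural next cases.

Third, we expect $Z$ to be a Fourier coefficient of the Borel Eisenstein series on the split group with the given diagram, attached to the subregular nilpotent orbit. We have neither proved nor used this. It would identify the Weyl groups generated by these beta integrals with those of the Lie groups themselves.

\end{document}
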